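\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\defeq}{\triangleq}
\newcommand{\eps}{\varepsilon}
\newcommand{\emp}{\varnothing}
\newcommand{\Step}{\textup{\textsc{Step}}}
\newcommand{\Run}{\textup{\textsc{Run}}}
\newcommand{\Dec}{\textup{\textsc{Decode}}}
\newcommand{\Extend}{\textup{\textsc{Extend}}}
\newcommand{\cL}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\allowdisplaybreaks

\title{Derandomizing Random Walks on Pushdown Graphs\\ with $O(\log^2 n)$ Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pushdown graph is the configuration graph of an automaton with a stack.
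Exponentially many vertices can lie within distance $k$ of the start.
We give a deterministic algorithm that approximates $k$-step walk probabilities
on such a graph to inverse-polynomial additive error, simultaneously in
polynomial time and $O(\log n\log k)$ space. Here $n$ is the size of the
automaton and $k\le\poly(n)$. Hence bounded-error polynomial-time logspace
machines with an auxiliary stack can be simulated in $\mathsf{SC}^2$.

We also construct a pseudorandom generator with seed length $O(\log^2 n)$ for
logspace machines with a stack and read-once randomness, regardless of their
running time. It fools every polynomial-size unambiguous context-free grammar.
The seed length matches Nisan's bound for machines without a stack, whereas the
generator for stack machines of [Bogdanov, Papakonstantinou, and Wan,
RANDOM 2012] has linear seed length.
\end{abstract}

\section{Introduction}\label{sec:intro}

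A randomized logspace computation is a random walk on a graph of polynomial
size. Saks and Zhou~\cite{SZ99} approximated such walks in $O(\log^{3/2}n)$
space, Yang~\cite{Y26} obtained nearly logarithmic space for well-conditioned
graphs, and a recent preprint of OpenAI~\cite{O26} proves
$\mathsf{BPL}=\mathsf{L}$. A randomized \emph{recursive} computation also has a
stack, so its configuration graph can be exponentially large and these
algorithms no longer give small space bounds.

We derandomize walks on these larger graphs.

\begin{definition}[Pushdown graph]\label{def:pushdown}
A pushdown system of size $n$ has a state set $Q$ and a stack alphabet $\Gamma$,
each of size at most $n$, and a transition table
\[
\Delta:Q\times\Gamma\times\{0,1\}\to Q\times(\Gamma\cup\{\mathsf{pop}\}).
\]
Its graph has vertex set $Q\times\Gamma^*$. A \emph{move} of the random walk
applies $\Delta$ to the state, the top symbol, and a fresh random bit. It enters
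the indicated state and either pushes the indicated symbol or pops.
Vertices with an empty stack are absorbing.
\end{definition}

Our first result assumes nothing about mixing, stationary probabilities, or the
pattern of pushes and pops.

\begin{theorem}\label{thm:main}
Fix $c>0$. There is a deterministic algorithm with the following guarantee.
Its input is a pushdown system of size $n$, a start vertex with a one-symbol
stack, an integer $2\le k\le n^c$, and a target that is either a vertex or a
state. It outputs $\widehat p$ satisfying
\[
\bigl|\widehat p-\Pr[\text{the walk is at the target after $k$ moves}]\bigr|
\le n^{-c},
\]
using $\poly(n)$ time and $O(\log n\log k)$ bits of work space.
\end{theorem}

The algorithm has no auxiliary stack. Recall that $\mathsf{SC}^2$ is the class
of languages decidable simultaneously in polynomial time and $O(\log^2n)$ space.

\begin{corollary}\label{cor:sc}
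If a language is decided with bounded error in polynomial time by a machine with
logarithmic work space, a stack, and read-once random bits, then it is in
$\mathsf{SC}^2$.
\end{corollary}

Without the random bits this is Cook's theorem on deterministic context-free
languages~\cite{C79}. Without the stack it is Nisan's theorem
$\mathsf{BPL}\subseteq\mathsf{SC}^2$~\cite{N94}.

Our second result is a generator that does not inspect the machine. A generator
$G$ \emph{$\eps$-fools} a set of strings if the probabilities of that set under
$G$ and under the uniform distribution differ by at most $\eps$.

\begin{theorem}\label{thm:prg}
For all $n,w\ge2$ and $0<\eps<1$, there is a generator with $n$ output bits and
seed length
\[
O\bigl(\log n\cdot\log(nw/\eps)\bigr)
\]
that $\eps$-fools the language of every unambiguous context-free grammar of size
$w$. The same holds for every one-way deterministic pushdown automaton of size
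$w$, with no restriction on the number of moves between input bits. Given the
seed, the output is computable in $O(\log(nw/\eps))$ work space.
\end{theorem}

Improving either $O(\log^2n)$ bound would improve Cook's simulation or Nisan's
generator~\cite{N92}. We do not prove that a deterministic stack machine with
logarithmic work space and polynomial time suffices in Corollary~\ref{cor:sc},
which would be the exact analogue of $\mathsf{BPL}=\mathsf{L}$.

The obstacle to ordinary derandomized squaring is that one half of a walk can
pass all of its random bits to the other half through the stack. We handle this
by conditioning on the short labels that generate a few blocks of random bits.
A hash function with sufficiently large constant independence survives a union
bound over these labels.
Finding good hash functions deterministically is harder, because even the first
one must pass tests that depend on long walks. We compute these tests from
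temporary hash functions for walks of half the length. Two Newton steps extend
the length and restore the precision, and then the temporary functions are
erased. The resulting recursion is binary and has logarithmic depth.

\subsection{Related work}

\paragraph{Probabilistic machines with a stack.}
Cheng, Huang, and Wu~\cite{CHW26} approximate the acceptance probabilities of
these machines in logspace-uniform $\mathsf{AC}^1$, even with multiplicative
error. Evaluating those circuits gives polynomial time or $O(\log^2n)$ space,
but is not known to give both.
Cheng and Wu~\cite{CW26} study $\mathsf{SC}$ simulations of models beyond
$\mathsf{BPL}$, including pushdown machines. Among their results is an
$\mathsf{SC}^2$ simulation of stack-free machines that visit each cell of a
two-way random tape a constant number of times.

Venkateswaran~\cite{V06} announced the containment in Corollary~\ref{cor:sc} in
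2006, but the recent literature does not treat it as established.
Cheng and Wu describe $\mathsf{SC}$ simulation beyond $\mathsf{BPL}$ as open,
and the account of pushdown machines in~\cite{CHW26} records an $\mathsf{SC}^2$
bound only in the deterministic case. Our proof does not use~\cite{V06}.

\paragraph{Pseudorandom generators.}
Bogdanov, Papakonstantinou, and Wan~\cite{BPW12} obtain linear stretch for
logspace machines with a stack. Their result allows constantly many passes over
the random tape, while ours concerns one pass.
Impagliazzo, Nisan, and Wigderson~\cite{INW94} fool protocols on a known network
with small separators. In our setting the network is a parse tree that depends on the
random bits. Forbes and Kelley~\cite{FK18} obtain seed length $O(\log^3n)$ for
the different model of read-once branching programs in an unknown order.
Our generator is Nisan's recursive construction with a hash family of higher
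independence. The new part is its analysis.

\paragraph{Origins of the tools.}
Searching for hash functions one level at a time is due to Nisan~\cite{N94}.
Our stack segments are in the spirit of the doubling simulation of
deterministic pushdown machines by Dymond and Ruzzo~\cite{DR00}.
Etessami and Yannakakis~\cite{EY09} applied Newton's method to recursive Markov
chains. Its interpretation through derivation trees appears in~\cite{EKL10},
and it is used for error reduction in~\cite{CHW26}.
Replacing one short description by the next also occurs in the bootstrapping
arguments of~\cite{DPTW25}. We follow Yang~\cite{Y26} in first describing a
one-dimensional target chain and then reaching it by a two-dimensional process.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Logarithms have base two, and $[n]\defeq\{1,\ldots,n\}$. Matrix rows are indexed
by starting states. A nonnegative matrix is \emph{substochastic} if every row
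sums to at most one. Stacks and lists are written from bottom to top, and
$\emp$ is the empty list.

\subsection{Clocked Systems}\label{subsec:clocked}
In Sections~\ref{sec:one-dim}--\ref{sec:implementation} we fix a \emph{clocked}
pushdown system. Each $q\in Q$ has a time $\tau(q)\in\{0,\ldots,T\}$, where
$T\ge1$, and there is an additional dead state $\bot\notin Q$. A move from $q$
enters either $\bot$ or a state of time $\tau(q)+1$. Every move from $\bot$ pops
and stays in $\bot$. Thus every walk eventually empties its stack.

The \emph{duration} of an entry $[q,v]$ of a $Q\times Q$ matrix is
$\tau(v)-\tau(q)$. A row indexed by $\bot$ is understood to be zero.

Set $L\defeq\lceil\log(T+1)\rceil$. After increasing $n$, assume that it is a
power of two and is at least $\max\{16,|Q|,|\Gamma|,2^L\}$. A computation is
\emph{efficient} if it takes $\poly(n)$ time and $O(L\log n)$ space.
A constant number of nested oracle calls preserves efficiency.
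Computed tables are never stored: their entries are recomputed on demand and
lie on a binary grid of $O(\log n)$ bits.

\subsection{Hash Functions}
Let $N$ be a power of two and let $\Omega\defeq\{0,1\}^{\log N}$ be the
\emph{label space}. We use the $d$-wise independent family of functions
$h:\Omega\to\Omega^a$ given by polynomials of degree less than $d$ over the field
with $N^a$ elements. A member is described by $da\log N$ bits and, for constant
$a$, can be evaluated in $O(\log(dN))$ work space.

\begin{lemma}\label{lem:sampler}
For even $d$, every $\varphi:\Omega^a\to[0,1]$, and every $\eta>0$,
\[
\Pr_h\Bigl[\,\bigl|\E_{\sigma\in\Omega}\varphi(h(\sigma))
-\E_{\gamma\in\Omega^a}\varphi(\gamma)\bigr|>\eta\Bigr]
\le\left(\frac{d^2}{4\eta^2N}\right)^{d/2}.
\]
\end{lemma}
\begin{proof}
Expand the $d$-th moment of the deviation. A $d$-tuple of labels contributes
zero unless each of its labels occurs at least twice. There are at most
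$N^{d/2}(d/2)^d$ such tuples, each contributing at most $N^{-d}$.
Apply Markov's inequality.
\end{proof}

\section{One-Dimensional Chain}\label{sec:one-dim}

We define processes at levels $t=0,\ldots,L$. A step at level $t$ consumes one
random label, and either removes the top segment of the stack or simulates at
least $2^t$ moves. Through Section~\ref{sec:implementation}, set
\[
\delta\defeq n^{-24},\qquad N\defeq n^{170}.
\]
Level $t$ depends on functions $h_1,\ldots,h_t:\Omega\to\Omega^4$ from the
$6$-wise independent family.

\subsection{Definitions and Invariants}

\begin{definition}[Segments]
A level-$0$ segment is a symbol of $\Gamma$. A level-$(t+1)$ segment is a list
of one or two level-$t$ segments, called its entries. The size of a segment is
the number of stack symbols in it. Its truncation to $k\ge1$ symbols keeps the
bottom $k$ symbols, or all of them if there are fewer, and deletes the lists
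that become empty.
\end{definition}

A level-$t$ step has the form
\[
\Step_t(q,s,\sigma)=(q',s',s'').
\]
It takes a state $q$, a level-$t$ segment $s$, and a label $\sigma$. It returns
the new state, the surviving part $s'$ of $s$, and a new segment $s''$ to be
placed above $s'$. Either segment may be $\emp$. The step is \emph{closing} if
$s'=\emp$ and \emph{full} otherwise.

\begin{definition}[Steps]\label{def:step}
$\Step_0$ makes one move, using the first bit of $\sigma$. A pop returns
$(q',\emp,\emp)$ and a push of $a$ returns $(q',s,a)$.

For a level-$(t+1)$ segment $s$ and $\gamma\in\Omega^4$, the procedure
$\Run_t(q,s,\gamma)$ starts with the list of entries of $s$, all marked
\emph{old}. Its $i$-th substep applies $\Step_t$ to the current state and top
entry, with label $\gamma_i$. The surviving part replaces that entry and keeps
its mark. The new segment is appended and marked \emph{new}. Empty segments are
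omitted. The procedure stops when the list is empty or two substeps have been
full. It returns the current state, the list of old entries, and the list of new
entries. Set
\[
\Step_{t+1}(q,s,\sigma)\defeq\Run_t(q,s,h_{t+1}(\sigma)).
\]
\end{definition}

\begin{lemma}\label{lem:invariants}
$\Run_t$ uses at most four substeps. Moreover, every level-$t$ step satisfies:
\begin{itemize}
\item $s'$ is empty or a truncation of $s$, and $s''$ is empty or a level-$t$
segment.
\item If the step is closing, then $s''=\emp$.
\item It simulates at least one move, and at least $2^t$ moves if it is full.
\end{itemize}
\end{lemma}
\begin{proof}
The properties hold at level zero. Assume them at level $t$.
Before the last substep of $\Run_t$, at most one substep was full, so at most
three entries have been in the list. The list is still nonempty, so at most two
substeps were closing. This gives at most four substeps in total.

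Only the top entry is ever changed, and new entries lie above old ones.
Hence the surviving old entries form a truncation of $s$. Only full substeps
create entries, so there are at most two new ones. The bottom entry can
disappear only in a closing substep that empties the list. Therefore a closing
step creates nothing, and a full step contains two full substeps.
\end{proof}

The \emph{level-$t$ process} keeps a stack of level-$t$ segments and repeatedly
applies $\Step_t$ to the top segment, using independent uniform labels.
Define the \emph{return matrix} $X_t(s)$ by
\[
X_t(s)[q,v]\defeq\Pr[\text{the process started at $(q,s)$ empties its stack in
state $v$}].
\]
It is substochastic and is supported on entries of positive duration. For a
list, set
\[
X_t(s_1,\ldots,s_m)\defeq X_t(s_m)\cdots X_t(s_1),\qquad X_t(\emp)\defeq I.
\]
Since the labels are independent, this is the return matrix of the whole list.
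In particular, $X_t(s)$ is also defined when $s$ is a level-$(t+1)$ segment.

\subsection{Short Names for Segments}

A segment can contain $2^t$ symbols. The next construction shows that a newly
created segment is determined by one label and $O(\log n)$ further bits.

\begin{definition}[Codes and names]\label{def:names}
A level-$0$ code is a pair $x\in(Q\cup\{\bot\})\times\Gamma$, and
$\Dec_0(\sigma,x)\defeq x$. A level-$(t+1)$ code is a triple $(x,i,b)$, where
$x$ is a level-$t$ code, $i\in[4]$, and $b\in\{0,1\}$. To define
$\Dec_{t+1}(\sigma,(x,i,b))$, set
\[
\gamma=h_{t+1}(\sigma),\qquad (q_1,s_1)=\Dec_t(\gamma_i,x).
\]
If $b=1$, $i\le3$, and $\Step_t(q_1,s_1,\gamma_{i+1})=(q_2,s',s'')$ is full,
return $q_2$ and the list $(s',s'')$, omitting $s''$ if it is empty.
Otherwise return $q_1$ and the list $(s_1)$.

A level-$t$ name is a tuple $(m,\sigma,x,k)$ with $0\le m\le t$, a level-$m$ code
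$x$, and $k\in[2^m]$. It denotes the segment of $\Dec_m(\sigma,x)$, truncated to
$k$ symbols and wrapped in $t-m$ singleton lists. A segment that has a name is
called named.
\end{definition}

The number of level-$t$ names is at most
\begin{equation}\label{eq:names}
(L+1)\cdot N\cdot 2n^2\,8^L\cdot2^L\le n^7N.
\end{equation}

\begin{lemma}\label{lem:names}
If $\Step_t(q,s,\sigma)=(q',s',s'')$ and $s''\ne\emp$, then
$(q',s'')=\Dec_t(\sigma,x)$ for some level-$t$ code $x$. Consequently, a step on a
named segment returns only named or empty segments, and the entries of a named
segment are named.
\end{lemma}
\begin{proof}
At level zero, take $x=(q',s'')$. At level $t+1$, the step is full and ends with
its second full substep. There are two cases.

\textbf{The last substep acts on an old entry.}
Then no new entry is present before it, so $s''$ consists of the single segment
that it creates. Use $(x,i,0)$, where $i$ is the index of this substep and $x$
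is its code from the induction hypothesis.

\textbf{The last substep acts on a new entry.}
This entry was created by the first full substep, say substep $i$, with code
$x$. An intervening closing substep would have removed it, so the last substep
has index $i+1$. Use $(x,i,1)$.

The consequences follow from Definition~\ref{def:names}, since a truncation of
a named segment is named.
\end{proof}

\subsection{Assembling the One-Dimensional Chain}

Fix $h_1,\ldots,h_t$. A \emph{test} is a triple $(q,s,v)$, where $q,v\in Q$ and
$s$ is a list of one or two named level-$t$ segments. Its duration is
$\tau(v)-\tau(q)$. Writing $(q',s',s'')=\Run_t(q,s,\gamma)$, define
\[
\varphi_{q,s,v}(\gamma)\defeq\bigl(X_t(s'')X_t(s')\bigr)[q',v]\in[0,1].
\]
These functions do not depend on $h_{t+1}$. A substep with a fresh label
preserves the expected return probability, so
$\E_\gamma\varphi_{q,s,v}(\gamma)=X_t(s)[q,v]$.

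\begin{definition}[Good hash function]
The deviation of $h$ on the test $(q,s,v)$ is
\[
\Bigl|\E_\sigma\varphi_{q,s,v}(h(\sigma))-X_t(s)[q,v]\Bigr|.
\]
The function $h_{t+1}$ is $D$-good if its deviation is at most $\delta$ on every
test of duration at most $D$.
\end{definition}

\begin{lemma}\label{lem:exists}
For every $h_1,\ldots,h_t$, some $h$ in the family has deviation at most
$\delta/2$ on all tests.
\end{lemma}
\begin{proof}
By \eqref{eq:names} there are at most $2n^{16}N^2$ tests. By
Lemma~\ref{lem:sampler}, a random $h$ fails one of them with probability at most
\[
2n^{16}N^2\left(\frac{36}{\delta^2N}\right)^3=2\cdot6^6\,n^{-10}<1.
\qedhere
\]
\end{proof}

For a level-$t$ segment $s$ and $j\ge t$, let $s^{(j)}$ denote $s$ wrapped in
$j-t$ singleton lists.

\begin{lemma}\label{lem:chain}
Let $t\le j\le L$, and suppose $h_{t+1},\ldots,h_j$ are $2^j$-good. For every
named level-$t$ segment $s$ and every entry $[q,v]$ of duration at most $2^j$,
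\begin{equation}\label{eq:estimator}
\Bigl|\Pr_\sigma\bigl[\Step_j(q,s^{(j)},\sigma)=(v,\emp,\emp)\bigr]
-X_t(s)[q,v]\Bigr|\le n^3\delta.
\end{equation}
\end{lemma}
\begin{proof}
Fix $t\le i<j$ and run the level-$(i+1)$ process from $(q,s^{(i+1)})$. Every
segment on its stack is named, by Lemma~\ref{lem:names}. At any moment, let
$\Psi$ be the probability that the level-$i$ process would return in state $v$
from the current state and the list of all entries of the current segments.

Suppose the state is $p\in Q$, the top segment is $u$, and the entries of the
other segments form the list $\Lambda$. The expected change of $\Psi$ in the
next step is
\[
\sum_{v'\in Q}
\Bigl(\E_\sigma\varphi_{p,u,v'}(h_{i+1}(\sigma))-X_i(u)[p,v']\Bigr)
X_i(\Lambda)[v',v].
\]
Here $\tau(p)\ge\tau(q)$, and only states with $\tau(v')\le\tau(v)$ contribute.
Goodness therefore bounds the absolute value of the sum by $n\delta$.
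After at most $T+1\le n$ steps the process is dead or its stack is empty, and
$\Psi$ is then the indicator of having returned in $v$. Its initial value is
$X_i(s^{(i)})[q,v]$. Hence
\[
\bigl|X_{i+1}(s^{(i+1)})[q,v]-X_i(s^{(i)})[q,v]\bigr|\le n^2\delta.
\]
Sum this bound over $i$. Finally, a level-$j$ run that begins with a full step
makes more than $2^j$ moves. Thus $X_j(s^{(j)})[q,v]$ equals the probability
in \eqref{eq:estimator}.
\end{proof}

\section{The Newton Step}\label{sec:newton}

To recognize a good hash function we need the return matrices to error well
below $\delta$, but Lemma~\ref{lem:chain} supplies only error $n^3\delta$.
This section recovers the lost precision and extends the estimates to longer
durations.

\subsection{Round Trips}

Let $U$ be a set of size $\poly(n)$. Suppose each $u\in U$ has a list of
$\poly(n)$ \emph{options} $(\omega,u',B)$. The weights $\omega$ are nonnegative
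and sum to at most one, $u'\in U$, and $B$ is a substochastic $Q\times Q$
matrix. The numbers in each list have a common denominator of $O(\log n)$ bits.
For a family of row vectors $F(u)\in\mathbb R^Q$, define
\[
(\cL F)(u)\defeq\sum_{(\omega,u',B)}\omega\,F(u')B.
\]
We call $\cL$ a \emph{round-trip operator}: its powers follow a chain in $U$ and
then apply the matrices in reverse order. We regard it as a matrix indexed by
$U\times Q$. The following is an adaptation of Nisan's algorithm~\cite{N94};
see also the two-way simulation in~\cite{CW26}.

\begin{lemma}\label{lem:round-trip}
Given oracle access to the options, the entries of $\cL^k$, for $k\le2^L$, can
be efficiently approximated to any prescribed inverse-polynomial error.
\end{lemma}
\begin{proof}
A \emph{sampler} assigns to each label $\xi$ two partial maps
$d_\xi:U\to U$ and $e_\xi:U\times Q\to Q$. Its matrix is
\[
A[(u,v),(u',p)]\defeq\Pr_\xi[d_\xi(u)=u',\ e_\xi(u,p)=v].
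\]
The matrix $\cL$ has a sampler whose label is a pair of uniform real numbers.
The first selects an option at $u$, and the second selects an entry from row $p$
of that option's matrix. Missing mass leaves the maps undefined. Restricting the
two numbers to a sufficiently fine grid gives a sampler with $N'=\poly(n/\eta)$
labels whose matrix $A_0$ is entrywise within $\eta$ of $\cL$.

Compose samplers with labels $\xi,\xi'$ by
\begin{equation}\label{eq:compose}
u\mapsto d_{\xi'}(d_\xi(u)),\qquad
(u,p)\mapsto e_\xi\bigl(u,e_{\xi'}(d_\xi(u),p)\bigr).
\end{equation}
For independent labels this multiplies their matrices. In particular, every
product of sampler matrices has entries in $[0,1]$.

Let $m=|U||Q|$ and take $N'>m^2/\eta^2$. Given the sampler for $A_i$, compose it
with itself, generating $(\xi,\xi')$ from one label by a pairwise independent
hash function. By Lemma~\ref{lem:sampler}, some function gives a matrix
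$A_{i+1}$ entrywise within $\eta$ of $A_i^2$. Find one by exhaustive search and
store it. Equation~\eqref{eq:compose} evaluates each map with at most three calls
to the preceding level, so the whole search is efficient.

If two sampler matrices differ entrywise by at most $\eta$, telescoping shows
that their $a$-th powers differ by at most $am^2\eta$. Therefore $A_L$ is within
$2^{L+1}m^2\eta$ of $\cL^{2^L}$. Choose $\eta$ accordingly. For a smaller power
$k$, add to $u$ a counter that decreases from $k$, and give a vertex whose
counter is zero the single option $(1,u,I)$.
\end{proof}

\subsection{A Single Newton Step}

Fix a level $t$ and its hash functions, and write $X=X_t$. In this subsection a
\emph{table} assigns a $Q\times Q$ matrix to every level-$t$ name. We use the
efficient implementation of $\Step_t$ on names from Lemma~\ref{lem:evaluate}
below.

\begin{lemma}[Newton step guarantees]\label{lem:newton}
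Let $\eps=n^{-a}$ for a fixed integer $a\ge4$. Suppose we have oracle access to a
table $\widetilde X$ that is within $\eps$ of $X$ on all entries of duration at
most $D$. Then we can efficiently compute a table whose error is at most
\begin{itemize}
\item $n^5\eps$ on all entries of duration at most $2D$, and
\item $n^5\eps^2$ on all entries of duration at most $D$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $Y\defeq\max\{\widetilde X-\eps,0\}$ on entries of duration at most $D$, and
$Y\defeq0$ elsewhere. Then $0\le Y\le X$, and $H\defeq X-Y$ is at most $2\eps$ on
entries of duration at most $D$. Set $Y(\emp)=I$ and $H(\emp)=0$.

\textbf{Linearization.}
Throughout, write $(q',s',s'')=\Step_t(q,s,\sigma)$. Define tables $R,C$ and a
linear operator $J$ on tables by
\begin{align*}
R(s)[q,\cdot]&\defeq\E_\sigma\bigl(Y(s'')Y(s')\bigr)[q',\cdot]-Y(s)[q,\cdot],\\
C(s)[q,\cdot]&\defeq\E_\sigma\bigl(H(s'')H(s')\bigr)[q',\cdot],\\
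(JF)(s)[q,\cdot]&\defeq\E_\sigma\bigl(F(s'')Y(s')+Y(s'')F(s')\bigr)[q',\cdot],
\end{align*}
where $F(\emp)=0$. Substituting $X=Y+H$ into the one-step identity
$X(s)[q,\cdot]=\E_\sigma(X(s'')X(s'))[q',\cdot]$ gives
\[
H=R+JH+C.
\]
A row of $JF$ uses only rows of $F$ with a strictly later starting time, so
$J^{2^L}=0$. Consequently,
\begin{equation}\label{eq:newton}
Z\defeq Y+\sum_{k<2^L}J^kR
\qquad\text{satisfies}\qquad
X-Z=\sum_{k<2^L}J^kC.
\end{equation}

\textbf{Rescaling to a round trip.}
Every entry of $R$ is at least $-4n\eps$. Indeed, above duration $D$ the
subtracted entry of $Y$ is zero. At duration at most $D$, we use
\[
X(s'')X(s')-Y(s'')Y(s')=H(s'')X(s')+Y(s'')H(s'),
\]
whose relevant entries are at most $2n\eps+2\eps$, together with $Y\le X$.

Let $\rho(q)\defeq n-\tau(q)$ for $q\in Q$, let $\rho(\bot)\defeq0$, and define
\[
\pi(s,q)\defeq\rho(q)-\bigl(Y(s)\rho\bigr)(q).
\]
This is zero if $s=\emp$ or $q=\bot$. Otherwise $1\le\pi(s,q)\le n$, because
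$Y(s)$ is substochastic and supported on positive durations.
Using $\rho(q')\le\rho(q)-1$, we obtain
\begin{align*}
\E_\sigma\Bigl[\pi(s'',q')+\sum_pY(s'')[q',p]\,\pi(s',p)\Bigr]
&=\E_\sigma\Bigl[\rho(q')-\bigl(Y(s'')Y(s')\rho\bigr)(q')\Bigr]\\
&\le\pi(s,q)-1-\bigl(R(s)\rho\bigr)(q)\\
&\le\pi(s,q)-1+4n^3\eps\\
&\le\pi(s,q).
\end{align*}
Let $U$ consist of the pairs $(s,q)$ of a name and a state in $Q$.
For each $\sigma$, give $(s,q)$ the options
\[
\left(\frac{\pi(s'',q')}{N\pi(s,q)},\ (s'',q'),\ Y(s')\right)
\quad\text{and}\quad
\left(\frac{Y(s'')[q',p]\,\pi(s',p)}{N\pi(s,q)},\ (s',p),\ I\right)
\quad(p\in Q),
\]
omitting those of weight zero. The preceding inequality says that the weights
sum to at most one. The resulting round-trip operator satisfies
$J=\Pi\cL\Pi^{-1}$, where $\Pi$ multiplies row $(s,q)$ by $\pi(s,q)$.
Thus Lemma~\ref{lem:round-trip} lets us compute $Z$ efficiently to error
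$\eps^2$.

\textbf{Error.}
Let $\|F\|$ be the largest $\ell_1$-norm of a row of $F$. The operator $\cL$ does
not increase this norm, so $\|\sum_{k<2^L}J^kF\|\le n^2\|F\|$. An entry of $JF$
depends only on entries of $F$ of smaller duration. The same bound therefore
holds after restricting both tables to any maximum duration.

Consider a nonzero product $H(s'')[q',p]\,H(s')[p,v]$ in an entry of $C$.
If that entry has duration at most $2D$, one factor has duration at most $D$ and
the other factor is at most one. If it has duration at most $D$, so do both
factors. The entries of $C$ are thus at most $2n\eps$ and $4n\eps^2$,
respectively. By \eqref{eq:newton}, the errors of $Z$ are at most $2n^4\eps$ and
$4n^4\eps^2$. Adding the computational error $\eps^2$ proves the lemma.
\end{proof}

\section{The Two-Dimensional Chain}\label{sec:two-dim}

We now search over both the level $t$ and the horizon $2^j$. The procedure
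$\Extend(t,j)$, for $0\le t\le j\le L$, works on one shared array
$h_1,\ldots,h_L$. If $t=j$, it does nothing. Otherwise it performs four steps.
\begin{enumerate}
\item Call $\Extend(t,j-1)$. Let $\widetilde X$ be the estimate of $X_t$ in
\eqref{eq:estimator} for horizon $2^{j-1}$.
\item Apply Lemma~\ref{lem:newton} to $\widetilde X$ with $D=2^{j-1}$ and
$\eps=n^{-21}$. Apply it to the result with $D=2^j$ and $\eps=n^{-16}$.
This gives oracle access to a table $Z$.
\item Let $Y\defeq\max\{Z-n^{-27},0\}$ on entries of duration at most $2^j$, and
$Y\defeq0$ elsewhere. Estimate deviations by using $Y$ in place of $X_t$.
Find a hash function $h$ whose estimated deviation is at most $3\delta/4$ on
every test of duration at most $2^j$.
\item Set $h_{t+1}\gets h$ and call $\Extend(t+1,j)$.
\end{enumerate}
The functions found in Step~1 are temporary. They are overwritten in Step~4.

\begin{lemma}[Final chain]\label{lem:extend}
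For any $h_1,\ldots,h_t$, the call $\Extend(t,j)$ leaves these functions
unchanged and ends with $2^j$-good functions $h_{t+1},\ldots,h_j$.
\end{lemma}
\begin{proof}
We induct on $j-t$. The case $j=t$ is vacuous.
By induction and Lemma~\ref{lem:chain}, the table $\widetilde X$ has error at
most $n^3\delta=n^{-21}$ up to duration $2^{j-1}$. The first Newton step gives
error $n^{-16}$ up to duration $2^j$, and the second gives error
$n^5n^{-32}=n^{-27}$ on those entries. Hence $0\le Y\le X_t$, with a gap of at
most $2n^{-27}$ up to duration $2^j$.

In a product of return matrices, replacing one factor by its approximation
changes an entry of duration at most $2^j$ by at most $2n^{-26}$, since all
factors are substochastic. A test function contains at most four factors and
its target value contains at most two. Every estimated deviation therefore has
error at most
\[
12n^{-26}\le\delta/4.
\]
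Lemma~\ref{lem:exists} shows that Step~3 finds a function, and any function that
it accepts is $2^j$-good. Goodness of $h_{t+1}$ depends only on
$h_1,\ldots,h_{t+1}$. The induction hypothesis for Step~4 finishes the proof.
\end{proof}

\section{Low-Space Implementation}\label{sec:implementation}

\subsection{Recursive Evaluation}

\begin{lemma}\label{lem:evaluate}
Given $h_1,\ldots,h_t$, a state, a label, and a name of $s$, one can efficiently
compute the state and names of the segments returned by $\Step_t$.
\end{lemma}
\begin{proof}
We implement the following routines together, by recursion on the level.
At level zero, sizes and decoding are immediate and a step is a table lookup.
\begin{itemize}
\item \textbf{Decoding.}
Given a label and a level-$(t+1)$ code, return the decoded state and names of
the entries of the decoded segment. In the notation of
Definition~\ref{def:names}, the segment $s_1$ has name $(t,\gamma_i,x,2^t)$.
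One decoding call and at most one step call at level $t$ suffice.
\item \textbf{Opening a name.}
Given a level-$(t+1)$ name $(m,\sigma,x,k)$, return its size and names of its
entries. If $m\le t$, the only entry has the same name. Otherwise decode,
obtain the sizes of the entries at level $t$, and adjust their truncations to
keep the bottom $k$ symbols.
\item \textbf{Stepping.}
Open the name and execute $\Run_t$ with at most four step calls.
The name of $s'$ is the input name with $k$ replaced by the total size of the
surviving old entries. The proof of Lemma~\ref{lem:names} constructs a code $x''$
for $s''$ from the codes returned by the substeps. Its name is
$(t+1,\sigma,x'',2^{t+1})$, where $\sigma$ is now the label of the step.
\end{itemize}
Each routine stores $O(\log n)$ bits and makes a constant number of calls to the
preceding level. The space is $O(L\log n)$ and the time is
$2^{O(L)}\poly(n)=\poly(n)$.
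\end{proof}

\subsection{Space Accounting}

\begin{lemma}\label{lem:space}
The call $\Extend(0,L)$ is efficient.
\end{lemma}
\begin{proof}
The shared array occupies $O(L\log n)$ bits. Both recursive calls decrease
$j-t$ by one, so there are fewer than $2^{L+1}\le2n$ calls and the depth is at
most $L$. A suspended call stores only $t$, $j$, and its position in the
procedure.

An entry of $\widetilde X$ is computed by enumerating $N$ labels and applying
Lemma~\ref{lem:evaluate}. This uses the stored hash functions and does not
repeat the search that produced them. An entry of $Z$ adds two nested uses of
Lemma~\ref{lem:newton}, so it too is efficient. Step~3 enumerates polynomially
many hash functions, tests, labels, and summands of matrix products, using
$O(\log n)$ further bits. This work space is released before Step~4.
\end{proof}

\section{The Oblivious Chain}\label{sec:oblivious}

The steps of Section~\ref{sec:one-dim} inspect the stack to decide when to take
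the next label. We now remove this dependence. This section has its own
parameters, and $n$ denotes the number of input bits.

\subsection{Interval Circuits}

\begin{definition}[Unambiguous $r$-interval circuit]
Each gate $g$ has a nonempty scope $I_g\subseteq[n]$ that is a union of at most
$r\le n$ intervals. A gate with a singleton scope computes a Boolean function
$f_g$ of that bit. Every other gate has a set of rules $g\to ab$, with $I_g$ the
disjoint union of $I_a$ and $I_b$, and computes
\[
f_g\defeq\sum_{g\to ab}f_af_b.
\]
The output gate has scope $[n]$. The circuit is unambiguous if every $f_g$ is
$\{0,1\}$-valued. Its size is the total number of gates and rules.
\end{definition}

We may assume that the output is not identically zero, and delete all
identically zero gates together with the rules that use them. Let $M\ge n$
bound the size. Define
\begin{equation}\label{eq:k}
k_g\defeq1+\sum_{g\to ab}(k_af_b+f_ak_b).
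\end{equation}
This function depends only on the bits in $I_g$. It measures the first-order
effect on $f_g$ of an equal error at every gate.

\begin{lemma}\label{lem:sensitivity}
On every input, $1\le k_g\le M$.
\end{lemma}
\begin{proof}
Set $c_{g,g}=1$, and for $g\ne g'$ set
$c_{g,g'}=\sum_{g\to ab}(c_{a,g'}f_b+f_ac_{b,g'})$. By induction, $c_{g,g'}$
vanishes unless $I_{g'}\subseteq I_g$, it depends only on the bits in
$I_g\setminus I_{g'}$, and $k_g=\sum_{g'}c_{g,g'}$.
In each rule, at most one of $I_a,I_b$ contains $I_{g'}$. Another induction
therefore gives
\[
c_{g,g'}f_{g'}\le f_g\le1.
\]
Changing the bits in $I_{g'}$ to make $f_{g'}=1$ shows that $c_{g,g'}\le1$.
\end{proof}

\subsection{A Single Hashing Step}

Partition $[n]$ into intervals of length at least two, called \emph{blocks}.
Suppose the contents of each block are a fixed function of a value in a finite
set $A$. For a distribution $\mu$ on $A$, let $p(\mu)$ be the expected output
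when the block values are drawn independently from $\mu$. Let $\nu$ be the
uniform distribution on $A$.

\begin{lemma}\label{lem:replace}
Let $0<\lambda\le1/(2M^3)$ and $\eta=\lambda/(32rM)$. There is a family of at
most $8rM|A|^{4r}$ functions $\varphi:A\to[0,1]$ with the following property.
If $|\E_\mu\varphi-\E_\nu\varphi|\le\eta$ for all of them, then
\[
|p(\mu)-p(\nu)|\le\lambda M.
\]
\end{lemma}
\begin{proof}
Let $\partial g$ be the set of blocks that meet both $I_g$ and its complement.
Then $|\partial g|\le2r$. Let $P^\mu_g$ be the expectation of $f_g$ as a function
of the values of the blocks in $\partial g$, with all other values drawn from
$\mu$. It is defined for all boundary values, including those outside the
support of $\mu$.

For a rule $g\to ab$, we have $\partial g\subseteq\partial a\cup\partial b$.
Call the blocks of $(\partial a\cup\partial b)\setminus\partial g$ the
\emph{inner} blocks of the rule. Once the values on $\partial a\cup\partial b$
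are fixed, $f_a$ and $f_b$ depend on disjoint sets of blocks. Hence, for every
gate with a nonsingleton scope,
\begin{equation}\label{eq:inside}
P^\mu_g=\sum_{g\to ab}\E_\mu\bigl[P^\mu_aP^\mu_b\bigr].
\end{equation}
Here and below, the expectation in a rule's term is over its inner blocks.

Write $P_g=P^\nu_g$, and let $K_g$ be the corresponding conditional expectation
of $k_g$ under $\nu$. Equation~\eqref{eq:k} and Lemma~\ref{lem:sensitivity} give
\[
K_g=1+\sum_{g\to ab}\E_\nu[K_aP_b+P_aK_b],\qquad 1\le K_g\le M.
\]
Define
\[
P_g^+\defeq P_g+\lambda K_g,\qquad
P_g^-\defeq\max\{P_g-\lambda K_g,0\}.
\]
These functions take values in $[0,2]$ and do not depend on $\mu$.
For $x,y,x',y'\ge0$, we have
$\max\{x-x',0\}\max\{y-y',0\}\ge xy-x'y-xy'$. Expanding the products therefore
gives
\begin{align}
\sum_{g\to ab}\E_\nu[P_a^+P_b^+]
&\le P_g+\lambda(K_g-1)+\lambda^2M^3\le P_g^+-\lambda/2,\label{eq:upper}\\
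\sum_{g\to ab}\E_\nu[P_a^-P_b^-]
&\ge P_g-\lambda K_g+\lambda.\label{eq:lower}
\end{align}

To specify a member of the family, choose a rule, a sign, one inner block, and
values for all other blocks in $\partial a\cup\partial b$. Take
$P_a^\pm P_b^\pm/4$ as a function of the remaining value. There are at most
$M\cdot2\cdot4r\cdot|A|^{4r}$ choices.

Suppose $\mu$ satisfies the hypothesis. Switching the inner blocks from $\nu$
to $\mu$ one at a time changes the left sides of \eqref{eq:upper} and
\eqref{eq:lower} by at most $M\cdot4r\cdot4\eta=\lambda/2$. Both sums are
nonnegative, so
\[
\sum_{g\to ab}\E_\mu[P_a^+P_b^+]\le P_g^+,\qquad
\sum_{g\to ab}\E_\mu[P_a^-P_b^-]\ge P_g^-.
\]
At a gate with a singleton scope, the block containing its bit is a boundary
block, so $P^\mu_g=P_g$. Induction on $|I_g|$ using \eqref{eq:inside} now gives
$P_g^-\le P_g^\mu\le P_g^+$ at every gate. The output gate has no boundary
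blocks, and the lemma follows.
\end{proof}

\subsection{Guarantees of the Generator}

\begin{theorem}\label{thm:interval}
For $M\ge n\ge2$, there is a generator with seed length $O(r\log n\log(M/\eps))$
that $\eps$-fools every unambiguous $r$-interval circuit of size at most $M$.
Given the seed, its output is computable in $O(\log(M/\eps))$ work space.
\end{theorem}
\begin{proof}
Append ignored input bits to make $n=2^\ell$. This adds $O(n)$ gates and rules,
which we absorb into $M$. Set
\[
\lambda=\frac{\eps}{2\ell M^3},\qquad
\eta=\frac{\lambda}{32rM},\qquad d=40r,
\]
and let $N$ be the least power of two with $N\ge(d/\eta)^4$. The seed consists
of a label and independent functions $h_1,\ldots,h_\ell:\Omega\to\Omega^2$ from
the $d$-wise independent family. Let $G_0(\sigma)$ be the first bit of $\sigma$,
and define by concatenation
\[
G_{t+1}(\sigma)\defeq G_t(\gamma_1)\,G_t(\gamma_2),
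\qquad(\gamma_1,\gamma_2)=h_{t+1}(\sigma).
\]
The output is $G_\ell$ of the seed's label. The seed has $(2d\ell+1)\log N$ bits,
and an output bit is obtained by following one branch of the recursion.

Let $p_t$ be the acceptance probability on a concatenation of outputs of $G_t$
with independent labels. Then $p_0$ is the uniform acceptance probability.
Fix $h_1,\ldots,h_t$ and apply Lemma~\ref{lem:replace} with blocks of length
$2^{t+1}$, the set $A=\Omega^2$, and block contents
$G_t(\gamma_1)G_t(\gamma_2)$. We have $p_t=p(\nu)$ and $p_{t+1}=p(\mu)$, where
$\mu$ is the distribution of $h_{t+1}(\sigma)$. By Lemma~\ref{lem:sampler},
\[
\Pr_{h_{t+1}}\bigl[|p_{t+1}-p_t|>\lambda M\bigr]
\le8rMN^{8r}\bigl(N^{-1/2}\bigr)^{20r}
\le\frac{8rM}{N}\le\lambda.
\]
Thus $\E|p_\ell-p_0|\le\ell(\lambda M+\lambda)\le\eps$.
\end{proof}

\section{Wrapping Up: Proofs of the Main Results}\label{sec:main-proofs}

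\subsection{Approximating Random-Walk Probabilities}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Build a clocked system with a new bottom symbol. It pushes the original start
symbol and simulates $k$ moves, stopping the simulation early if the bottom
symbol is exposed. It then pops the whole stack, comparing the simulated state
and, if required, the stack with the target. The last pop enters an accepting
state exactly when they match. This system has $T=O(k)$ and polynomial size.

Let $n'=\poly(n)$ be a power of two that meets the requirements of
Section~\ref{subsec:clocked} for this system and is at least $n^c$.
Use $n'$ as the size parameter and run $\Extend(0,L)$.
By Lemmas~\ref{lem:extend} and~\ref{lem:chain}, enumerating one label now
approximates every entry of $X_0$ to error $(n')^{-21}$. Sum the appropriate
entries over the at most $n'$ accepting states. The error is at most $n^{-c}$.
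Lemmas~\ref{lem:evaluate} and~\ref{lem:space} give polynomial time and space
$O(L\log n')=O(\log k\log n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sc}]
On a fixed input, let a state record the machine's finite control, work tape,
and input and work head positions. There are polynomially many states, and
transitions are computable in logspace. Protect the bottom of the stack with a
marker and express each stack operation by constantly many pushes and pops.
Let the machine enter a single accepting state upon acceptance and push forever
in that state. Apply Theorem~\ref{thm:main} with this target, a polynomial $k$
exceeding the running time, and error below $1/6$. Accept if the estimate
exceeds $1/2$.
\end{proof}

\subsection{Fooling Grammars and Stack Machines}

\begin{proof}[Proof of Theorem~\ref{thm:prg}]
We use the standard grammar transformations from~\cite{HU79}. Split long
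right-hand sides into binary ones, eliminate empty and unit productions, and
remove useless nonterminals. This gives a grammar in Chomsky normal form of size
$\poly(w)$ with the same nonempty words, and it preserves unambiguity.
Since every remaining nonterminal is useful, each has at most one parse tree
for any given word.

Create a gate $(V,I)$ for each nonterminal $V$ and interval $I\subseteq[n]$.
If $I$ is a singleton, the gate tests whether $V$ produces that bit. Otherwise it
has one rule for each production $V\to V'V''$ and each split of $I$ into two
nonempty intervals. The gate counts the parse trees of the substring on $I$
from $V$. This is an unambiguous $1$-interval circuit of size $\poly(nw)$, so
Theorem~\ref{thm:interval} applies.

Given a one-way deterministic pushdown automaton, add a position counter and
make it empty its stack exactly when it accepts an $n$-bit input.
The standard construction with nonterminals (state, stack symbol, return
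state) gives a grammar of size $\poly(nw)$ whose leftmost derivations correspond
bijectively to accepting computations. This grammar is unambiguous, and its size
does not depend on the running time. The first part now applies.
\end{proof}

\begin{thebibliography}{DPTW25}

\bibitem[BPW12]{BPW12}
A.~Bogdanov, P.~A. Papakonstantinou, and A.~Wan.
Pseudorandomness for linear length branching programs and stack machines.
In \emph{RANDOM}, 2012.

\bibitem[CHW26]{CHW26}
K.~Cheng, S.~Huang, and R.~Wu.
High precision multiplicative-error approximation of $\#\mathsf{SAC}^1$
functions in logspace uniform $\mathsf{AC}^1$. arXiv:2610.25623, 2026.

\bibitem[Coo79]{C79}
S.~A. Cook.
Deterministic CFL's are accepted simultaneously in polynomial time and log
squared space. In \emph{STOC}, 1979.

\bibitem[CW26]{CW26}
K.~Cheng and R.~Wu.
SC derandomization for regular ROBPs and models beyond BPL.
arXiv:2609.23603, 2026.

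\bibitem[DPTW25]{DPTW25}
D.~Doron, E.~Pyne, R.~Tell, and R.~Williams.
When connectivity is hard, random walks are easy with non-determinism.
In \emph{STOC}, 2025.

\bibitem[DR00]{DR00}
P.~W. Dymond and W.~L. Ruzzo.
Parallel RAMs with owned global memory and deterministic context-free language
recognition. \emph{J. ACM}, 47(1), 2000.

\bibitem[EKL10]{EKL10}
J.~Esparza, S.~Kiefer, and M.~Luttenberger.
Newtonian program analysis. \emph{J. ACM}, 57(6), 2010.

\bibitem[EY09]{EY09}
K.~Etessami and M.~Yannakakis.
Recursive Markov chains, stochastic grammars, and monotone systems of nonlinear
equations. \emph{J. ACM}, 56(1), 2009.

\bibitem[FK18]{FK18}
M.~A. Forbes and Z.~Kelley.
Pseudorandom generators for read-once branching programs, in any order.
In \emph{FOCS}, 2018.

\bibitem[HU79]{HU79}
J.~E. Hopcroft and J.~D. Ullman.
\emph{Introduction to Automata Theory, Languages, and Computation}.
Addison-Wesley, 1979.

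\bibitem[INW94]{INW94}
R.~Impagliazzo, N.~Nisan, and A.~Wigderson.
Pseudorandomness for network algorithms. In \emph{STOC}, 1994.

\bibitem[Nis92]{N92}
N.~Nisan.
Pseudorandom generators for space-bounded computation.
\emph{Combinatorica}, 12(4), 1992.

\bibitem[Nis94]{N94}
N.~Nisan.
$\mathsf{RL}\subseteq\mathsf{SC}$. \emph{Computational Complexity}, 4, 1994.

\bibitem[Ope26]{O26}
OpenAI.
Exact derandomization of logarithmic space:
$\mathsf{L}=\mathsf{RL}=\mathsf{BPL}$. Preprint, September 2026.

\bibitem[SZ99]{SZ99}
M.~Saks and S.~Zhou.
$\mathrm{BP_HSPACE}(S)\subseteq\mathrm{DSPACE}(S^{3/2})$.
\emph{J. Comput. Syst. Sci.}, 58(2), 1999.

\bibitem[Ven06]{V06}
H.~Venkateswaran.
Derandomization of probabilistic auxiliary pushdown automata classes.
In \emph{CCC}, 2006.

\bibitem[Yan26]{Y26}
J.~Yang.
Approximating random walks in $\widetilde O(\log n+\log^2\kappa)$ space for
$\kappa$-conditioned graphs. arXiv:2610.06796, 2026.

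\end{thebibliography}

\end{document}
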